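# Effective bounds for generalized Fermat equations of signature $(2,r,2p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an effective form of the Darmon–Granville theorem when the branch points are numerous compared with certain Galois cohomology groups. The proof combines a Golod–Shafarevich tower with the arithmetic Hodge index theorem. It uses no Frey variety and no hypothesis on Mordell–Weil ranks. As an application, we bound effectively the primitive solutions of $rx^2+z^{2p}=y^r$, for all large primes $r\equiv3\pmod 8$ and all primes $p\le r^2/30$ not dividing $r(r-1)$. We also treat $x^2+z^{2p}=y^N$ when $N$ is a product of two odd primes.

## 1. Introduction

### 1.1. The generalized Fermat equation

Let $A,B,C$ be non-zero integers. An integer solution $(a,b,c)$ of
$$Ax^q+By^r=Cz^p$$
is *primitive* if $\gcd(Aa,Bb,Cc)=1$, and *non-trivial* if $abc\ne0$. When $1/q+1/r+1/p<1$, there are finitely many primitive solutions by a theorem of Darmon and Granville [DG]. Their proof goes through Faltings' theorem, so it does not bound the solutions and gives no way of finding them.

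### 1.2. The modular method and other approaches

Darmon's program [Da] attacks these equations with Frey abelian varieties. Cazorla García, Koutsianas and Villagra Torcomian [CKV] carried it out in signature $(2,r,p)$. They applied it to the case $r=5$ of
$$rx^2+z^{2p}=y^r,\tag{1.1}$$
excluding the solutions with $2\mid x$ and $3\mid y$ for $p\geq7$, $p\neq 11$. For $z$ a prime power, (1.1) had been studied in [LMT].

The main obstacle in this program comes from trivial solutions, such as $(0,1,1)$ in (1.1). In [CPV] they are removed by assuming a conjecture from Darmon's program. Recent unconditional results in which two exponents vary impose local conditions on the solution [BCDF] or on the coefficients [Fr], and they take $p$ large in terms of $r$.

The known effective cases of Faltings' theorem are also restricted. The methods of Chabauty and Manin–Demjanenko need a Mordell–Weil group of small rank (see [CVV]), and that of Alpöge [Al] needs a map to a Hilbert modular variety.

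### 1.3. Our contribution

Let $L$ be a number field, $p$ an odd prime, and $S$ a finite set of finite places of $L$ containing those above $p$. Let $\mathcal B\subset\mathbb P^1(L)$ consist of $n+1\ge5$ points which remain distinct modulo every finite place $v\notin S$.

We call $x\in\mathbb P^1(L)\setminus\mathcal B$ *admissible* if, at each finite place $v\notin S$, its intersection multiplicity with each point of $\mathcal B$ is divisible by $p$. These are the points counted by the Darmon–Granville theorem. Let $\delta(x)$ be the dimension of the subspace of $L^\times/L^{\times p}$ spanned by the cross-ratios of $x$ with three distinct points of $\mathcal B$. Put
$$h_k=\dim_{\mathbb F_p}H^1(G_{L,S},\mu_p^{\otimes k}).$$

**Theorem 1.1.** *Let $\delta\geq 0$ be an integer such that*
$$\delta+\sum_{k\ge2}\frac{h_k}{(n-1)^{k-1}}<n-1,\tag{1.2}$$
*and let $y$ be an admissible point with $\delta(y)\le\delta$. Then the height of every admissible point $x$ with $\delta(x)\le\delta$ is bounded by a constant effectively computable from $L,p,S,\mathcal B$ and $y$.*

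The proof has three steps.

1. Inequality (1.2) says that the Galois image acting on the pro-$p$ fundamental group grows more slowly than that group does.
2. The Golod–Shafarevich theorem then gives an infinite tower of coverings, over a number field of bounded degree, in which $x$ and $y$ both split completely.
3. In this tower, the Hodge index theorem forces the primes where $x$ meets $y$ to spread evenly over the fibre above $y$. Each prime is attached to a single point of that fibre, and this is incompatible with $x$ having large height.

Each step has antecedents. The comparison of growth rates is suggested by Kim's work [Ki]. Towers with a split point were studied by Ihara [Ih] and Frey–Kani–Völklein [FKV], and imposing deep relations on a Golod–Shafarevich group is a standard device [Er, HMR]. Step 3 is related to Bombieri's form of Weil's decomposition theorem [Bom] and to Bost's Lefschetz theorems [Bos].

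### 1.4. Diophantine applications

**Theorem 1.2.** *For every integer $m\ge1$ there is an effectively computable $r_0(m)$ with the following property. Let $r\equiv3\pmod4$ be a prime with $r\ge r_0(m)$, and let $p\le r^2/30$ be a prime not dividing $r(r-1)$. Let $B\in\{1,4\}$, and let $(A,C)$ be $(r,m^2)$ or $(1,rm^2)$. Then the non-trivial primitive solutions of*
$$Ax^2+Cz^{2p}=By^r,\tag{1.3}$$
*with $y$ odd if $B=1$, are bounded by an effectively computable function of $m,r,p$.*

The parity condition is automatic when $r\equiv3\pmod8$. Thus, for each large prime $r$ in this class, there is an algorithm which solves (1.1) for all but $O(\log r)$ of the primes $p\le r^2/30$. Small $r$ and larger $p$ are covered under a regularity hypothesis in Proposition 6.4.

The second application is to an equation with all coefficients equal to $1$.

**Theorem 1.3.** *Let $N$ be a sufficiently large product of two odd primes, not necessarily distinct. For all but at most $5\sqrt N$ of the primes $p\le N^{3/2}/30$, the primitive solutions of*
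$$x^2+z^{2p}=y^N\tag{1.4}$$
*are bounded by an effectively computable function of $N$ and $p$. The excluded primes can be listed effectively.*

To our knowledge, no effective bound for (1.1) or (1.4) in these ranges appears in the literature. The results fall short of the aim of Darmon's program, since we do not show that non-trivial solutions are absent, and the bounds are far too large for a search. The method also uses the factor $2$ in the exponent $2p$.

### 1.5. Organization of the paper

Section 2 bounds the height of a point that splits in a large covering. Section 3 studies the Galois action on the fundamental group. Section 4 builds the tower and proves Theorem 1.1. After estimating the numbers $h_k$ in Section 5, we prove Theorems 1.2 and 1.3 in Sections 6 and 7.

### 1.6. Notation

- $G_L$ is the absolute Galois group of $L$, and $G_{L,S}$ is its largest quotient unramified at the finite places outside $S$.
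- $F=L(\zeta_p)$, and $G$ is the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $S$. It is finitely generated.
- $\operatorname{rk}_p\operatorname{Cl}(E)$ is the $p$-rank of the class group of a number field $E$.
- Subgroups of profinite groups are closed, and generators are topological generators.
- All constants, including those implied by $O$ and $o$, are effective.

## 2. Heights of points that split in a covering

Let $E$ be a number field containing $\zeta_p$, let $X/E$ be a smooth projective geometrically connected curve, and fix $Q\in X(E)$. In this section $c$ denotes positive constants depending only on $E,X,Q$ and $p$. A finite group has *length at most $j$* if it has a subnormal series with $j$ elementary abelian $p$-quotients.

Fix a regular projective model $\mathcal X/\mathcal O_E$. On the complex curves $X_\sigma(\mathbb C)$ choose the following, compatibly with complex conjugation:

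- a Riemannian metric;
- a number $\rho>0$ such that balls of radius at most $3\rho$ are simply connected;
- a symmetric Green function $g(\cdot,\cdot)$ for the diagonal, smooth off the diagonal and zero at distance at least $\rho$.

For $P\in X(E)$, let $\widehat P$ be the arithmetic divisor given by the closure of $P$ and the function $g(P,\cdot)$. Put $h(P)=\widehat P\cdot\widehat Q$. Up to normalization and bounded terms, $h(P)$ and $-\widehat P^2$ are Weil heights for $Q$ and for the canonical class, respectively. Hence
$$-\widehat P^2\le c\,h(P)\qquad\text{if }h(P)\ge2.\tag{2.1}$$

We use the arithmetic Hodge index theorem of Faltings and Hriljac in the following form [Bos, §5]. On a regular projective arithmetic surface with geometrically connected generic fibre, the intersection pairing is negative semi-definite on real arithmetic divisors of generic degree $0$.

**Lemma 2.1.** *Let $v$ be a finite place of $E$, with completed local ring $\mathcal O_v$ and uniformizer $\varpi$. Let $\Gamma$ have length at most $j$. A $\Gamma$-torsor over $\mathcal O_v[[T]][1/\varpi]$ which is trivial at $T=0$ becomes trivial over $\mathcal O_v[[T/p^{3j}]][1/\varpi]$.*

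*Proof.* Let $\Gamma/\Gamma_1$ be the first quotient in the series. The base ring is factorial and contains $\zeta_p$, so the associated $\Gamma/\Gamma_1$-torsor is obtained by extracting $p$-th roots of units $u$. Each $u(0)$ is a $p$-th power, so we may assume $u(0)=1$. Then $u\in1+T\mathcal O_v[[T]]$.

The numbers $\binom{1/p}{k}p^{3k}$ are $v$-integral, so $u$ is a $p$-th power in $\mathcal O_v[[T/p^3]]$. Over this ring, with $\varpi$ inverted, the torsor is a disjoint union of $\Gamma_1$-torsors, each trivial at $T=0$. We conclude by induction on $j$. ∎

**Proposition 2.2.** *Let $\Gamma$ have length at most $j$, and let $Y\to X$ be a geometrically connected étale $\Gamma$-torsor. Suppose that its fibres over $Q$ and over a point $P\ne Q$ of $X(E)$ consist of $E$-rational points. If $2\le h(P)\le|\Gamma|$, then*
$$\log h(P)\le cj.$$

*Proof.* Write $H=h(P)$. We may assume that $H$ is large and that $j\le\log H$.

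*Step 1: models.* The completed local ring of $\mathcal X$ at a closed point of a section is $\mathcal O_v[[T]]$, with the section given by $T=0$. Blowing up that point replaces $T$ by $T/\varpi$. For each $v\mid p$, blow up the closed point of $P$ successively $3j\operatorname{ord}_v(p)$ times, and then do the same for $Q$. Call the result $\mathcal X'$.

From now on, intersections on $X$ are computed on $\mathcal X'$. Let $i_v$ be the local term of $\widehat P\cdot\widehat Q$ at a place $v$. Each blow-up changes $\widehat P^2$, $\widehat Q^2$ and $\widehat P\cdot\widehat Q$ by at most $\log Nv$. By (2.1),
$$a:=-\widehat P^2\le cH,\qquad b:=-\widehat Q^2\le cj,\qquad\Big|\sum_vi_v-H\Big|\le cj.\tag{2.2}$$
For finite $v$, the number $i_v$ is a non-negative integer multiple of $\log Nv$. For infinite $v$ we have $i_v\ge-c$.

Apply Lemma 2.1 at every finite place, noting that $p$ is a unit at $v\nmid p$. It shows that the normalization of $\mathcal X'$ in $Y$ is étale and totally split over every closed point of $P$ and of $Q$. Let $\mathcal Y$ be a resolution of this normalization which leaves its regular locus unchanged.

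*Step 2: intersections on $\mathcal Y$.* Let $P_\gamma$ and $Q_\gamma$, for $\gamma\in\Gamma$, be the points above $P$ and $Q$. Give $P_\gamma$ the Green function obtained by pulling back $g(P,\cdot)$ to the sheet through $P_\gamma$ and extending by zero. Do the same for $Q_\gamma$.

The covering is locally trivial along $P$ and $Q$ at every place. Therefore the $\widehat P_\gamma$ are pairwise orthogonal with square $-a$, and the $\widehat Q_\gamma$ are pairwise orthogonal with square $-b$. For the same reason, at each place $v$ the divisor $\widehat P_1$ has local intersection $i_v$ with one divisor $\widehat Q_{\gamma(v)}$, and $0$ with all the others. Thus
$$w_\gamma:=\widehat P_1\cdot\widehat Q_\gamma=\sum_{v:\ \gamma(v)=\gamma}i_v.$$

*Step 3: an upper bound.* Let $\bar w$ be the mean of the $w_\gamma$, and put $V=\sum_\gamma(w_\gamma-\bar w)^2$. The divisors
$$D_1=\widehat P_1-\frac1{|\Gamma|}\sum_\gamma\widehat P_\gamma,\qquad D_2=\sum_\gamma(w_\gamma-\bar w)\widehat Q_\gamma$$
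have degree $0$. The divisor $\sum_\gamma\widehat P_\gamma$ has the same intersection with every $\widehat Q_\gamma$, so $D_1\cdot D_2=V$. Also $-D_1^2=a(1-|\Gamma|^{-1})$ and $-D_2^2=bV$.

The Hodge index theorem and the Cauchy–Schwarz inequality give $V\le ab$. Using (2.2) and $|\Gamma|\ge H$, we obtain
$$\sum_\gamma w_\gamma^2=V+\frac1{|\Gamma|}\Big(\sum_vi_v\Big)^2\le cjH.\tag{2.3}$$

*Step 4: a lower bound.* Put $i_v^+=\max(i_v,0)$. Only the infinite places can have $i_v<0$, so
$$\sum_v(i_v^+)^2\le\sum_\gamma\Big(\sum_{\gamma(v)=\gamma}i_v^+\Big)^2\le2\sum_\gamma w_\gamma^2+c.$$
A finite place with $0<i_v<\frac12\log H$ has $Nv<\sqrt H$. Hence the places with $i_v<\frac12\log H$ contribute at most $c\sqrt H\log H$ to $\sum_v i_v$. By (2.2),
$$\sum_v(i_v^+)^2\ge\tfrac12\log H\,\big(H-cj-c\sqrt H\log H\big)\ge\tfrac14H\log H.$$
Comparing with (2.3) proves the proposition. ∎

## 3. The Galois action on the fundamental group

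We return to the setting of §1.3, and put $U=\mathbb P^1\setminus\mathcal B$. Let $\Pi$ be the largest pro-$p$ quotient of $\pi_1(U_{\bar L})$ in which the inertia groups have exponent $p$:
$$\Pi=\Big\langle\gamma_a\ (a\in\mathcal B)\ \Big|\ \gamma_a^p=1,\ \prod_a\gamma_a=1\Big\rangle.$$
The corresponding quotient $\mathcal U$ of $\pi_1(U)$ is an extension of $G_L$ by $\Pi$. A point $x\in U(L)$ gives a section $s_x\colon G_L\to\mathcal U$, well defined up to conjugation by $\Pi$. We choose one, and write $\rho_x\colon G_L\to\operatorname{Aut}(\Pi)$ for the resulting action.

Let $I$ be the augmentation ideal of $\mathbb F_p[[\Pi]]$, and put
$$\Pi_k=\{g\in\Pi: g-1\in I^k\},\qquad \mathcal A_k=\{\sigma\in\operatorname{Aut}(\Pi):(\sigma-1)I\subset I^{k+1}\}.$$
An automorphism $\sigma$ lies in $\mathcal A_k$ if and only if $\sigma(\gamma_a)\gamma_a^{-1}\in\Pi_{k+1}$ for all $a$. In that case $(\sigma-1)I^j\subset I^{j+k}$ for all $j$. The group $\mathcal A_1$ is pro-$p$.

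The points of $\mathcal B$ are rational, so $G_L$ acts on $I/I^2=\Pi/\Pi_2$ through the mod $p$ cyclotomic character $\omega$. It therefore acts on $I^k/I^{k+1}$ through $\omega^k$. In particular $\rho_x(G_F)\subset \mathcal A_1$.

**Lemma 3.1.** *Let $x,y$ be admissible, and put $\kappa(\sigma)=s_x(\sigma)s_y(\sigma)^{-1}\in\Pi$. The restrictions of $\rho_x$, $\rho_y$ and $\kappa$ to $G_F$ factor through $G$.*

*Proof.* Let $I_v\subset G_L$ be an inertia group at a finite place $v\notin S$. Let $M$ be its fixed field, and let $\mathcal O\subset M$ be the strict henselization at $v$.

Since $v\nmid p$, Grothendieck's specialization theorem [SGA1, XIII] shows that every Galois $p$-covering of $U_{\bar L}$ extends uniquely to an étale Galois covering of $U_{\mathcal O}$, tame along $\mathcal B$. This gives a retraction onto $\Pi$ from the inverse image of $I_v$ in $\mathcal U$. Its kernel $I'$ commutes with $\Pi$ and maps isomorphically onto $I_v$.

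For a covering whose group is a quotient of $\Pi$, the fibre at $x$ splits over $M$. This is clear if $x$ does not meet $\mathcal B$ at $v$. Otherwise $x$ meets a branch point with local equation $T$. By Abhyankar's lemma the covering is locally a disjoint union of coverings $w^e=T$ with $e\mid p$, and $T(x)$ is a $p$-th power in $M$ by admissibility.

Hence $s_x(I_v)=I'$, and likewise $s_y(I_v)=I'$. The homomorphism $(\kappa,\rho_y)\colon G_F\to\Pi\rtimes \mathcal A_1$ is therefore unramified outside $S$. Its target is pro-$p$, and it determines $\rho_x$. ∎

**Proposition 3.2.** *Let $x$ be admissible. Then $\rho_x(G)$ has a finite generating set $\bigcup_{k\ge1}\Sigma_k$, where $\Sigma_k\subset \mathcal A_k$, $|\Sigma_1|\le\delta(x)$, and $|\Sigma_k|\le h_k$ for $k\ge2$.*

*Proof.* Let $\overline G^k$ be the image of $\rho_x^{-1}(\mathcal A_k)$ in the Frattini quotient $\overline G$ of $G$. By compactness, $\bigcap_k\overline G^k$ is the image of $\ker\rho_x$. By Burnside's basis theorem it suffices to bound the dimensions of the quotients $\overline G^k/\overline G^{k+1}$.

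The map $\sigma\mapsto\sigma-1$ embeds $\mathcal A_k/\mathcal A_{k+1}$ in $\operatorname{Hom}(I/I^2,I^{k+1}/I^{k+2})$, on which $G_L$ acts through $\omega^k$. Thus $\Delta=\operatorname{Gal}(F/L)$ acts on $\overline G^k/\overline G^{k+1}$ through $\omega^k$. Since $p\nmid|\Delta|$,
$$\dim\overline G^k/\overline G^{k+1}\le\dim\operatorname{Hom}_\Delta(\overline G,\mu_p^{\otimes k})=h_k.$$

For $k=1$ we need the sharper bound $\delta(x)$. Let $X_x\to\mathbb P^1$ be the covering defined by the subgroup $\Pi_2s_x(G_L)$. It is obtained by extracting $p$-th roots of the functions $f_{bc}$, for distinct $b,c\in\mathcal B$, which have divisor $(b)-(c)$ and satisfy $f_{bc}(x)=1$. Its points above $a\in\mathcal B$ are determined by $p$-th roots of the numbers $f_{bc}(a)$ with $b,c\ne a$. These numbers are cross-ratios of $x,a,b,c$.

Suppose that $\sigma\in G_F$ fixes the $p$-th roots of all these cross-ratios. Then it fixes the points of $X_x$ above each $a$. So the decomposition group at $a$ with inertia subgroup $\langle\gamma_a\rangle$ contains an element $g\,s_x(\sigma)$ with $g\in\Pi_2$. This element commutes with $\gamma_a$, because $\omega(\sigma)=1$. Hence
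$$\rho_x(\sigma)(\gamma_a)=g^{-1}\gamma_ag\equiv\gamma_a\pmod{\Pi_3},$$
and $\rho_x(\sigma)\in \mathcal A_2$. By Kummer theory, $\rho_x^{-1}(\mathcal A_2)$ has index at most $p^{\delta(x)}$ in $G$. ∎

## 4. A tower in which two points split

We use the Golod–Shafarevich theorem in the following form [Er]. Suppose that a pro-$p$ group has a presentation with $n$ generators and relations of Zassenhaus depths at least $d_1,d_2,\dots$. If
$$1-nt+\sum_it^{d_i}<0\tag{4.1}$$
for some $0<t<1$, then the group is infinite. We call $t^{d_i}$ the *cost* of the $i$-th relation. Throughout this section $t=1/(n-1)$.

**Proposition 4.1.** *Let $x$ and $y$ be as in Theorem 1.1. There exist a quotient $\Gamma$ of $\Pi$ and a finite extension $E/F$ with the following properties.*

1. *The extension $E/F$ is unramified outside $S$, and its degree is effectively bounded independently of $x$.*
2. *The map $\Pi\to\Gamma$ extends to a homomorphism $\pi_1(U_E)\to\Gamma$ which is trivial on $s_x(G_E)$ and $s_y(G_E)$.*
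3. *The group $\Gamma$ has a presentation with $n$ generators and relations of depth at least $2$, for which the left side of (4.1) is at most $-2t/9$.*

*Proof.* The group $\Pi$ has $n$ generators $\gamma_1,\dots,\gamma_n$ and $n+1$ relations of depth at least $p\geq 3$. Since $n\ge4$,
$$1-nt+(n+1)t^p\le-t+\tfrac59t=-\tfrac49t.$$
We add two sets of relations, each of total cost at most $t/9$.

*Step 1: trivializing the two actions.* Define $b_j\geq 0$ by
$$\sum_{j\ge0}b_jT^j=\Big(1-\delta T-\sum_{k\ge2}h_kT^k\Big)^{-1}.$$
By (1.2) this series converges at $T=t$. Choose $j_0\ge1$, independent of $x$, with
$$2n\sum_{j\ge j_0}b_jt^{j+1}\le t/9.$$

Let $\mathcal F$ be the free pro-$p$ group on the generators of Proposition 3.2. Its completed group algebra is the ring of non-commutative power series in the elements $\sigma-1$. Give $\sigma-1$ degree $k$ when $\sigma\in\Sigma_k$, and let $\mathcal F_j$ consist of the $f$ such that $f-1$ has no terms of degree less than $j$.

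There are at most $b_j$ monomials of degree $j$, so $\dim\mathcal F_j/\mathcal F_{j+1}\le b_j$. A monomial of degree $j$ sends $I$ into $I^{j+1}$, so $\mathcal F_j$ maps into $\mathcal A_j$. The image $R_x$ of $\mathcal F_{j_0}$ therefore has index at most $p^{b_1+\dots+b_{j_0-1}}$ in $\rho_x(G)$. It is generated by a set consisting of at most $b_j$ elements of $\mathcal A_j$ for each $j\ge j_0$. Define $R_y$ in the same way.

For each of these generators $\sigma$ of $R_x$ or $R_y$, impose on $\Pi$ the $n$ relations $\sigma(\gamma_i)\gamma_i^{-1}$. If $\sigma\in \mathcal A_j$ they have depth at least $j+1$, so the total cost is at most $t/9$. Let $q$ be the resulting quotient map. The automorphisms $\sigma$ with $q\circ\sigma=q$ form a closed subgroup, which contains $R_x$ and $R_y$.

*Step 2: identifying the two sections.* The subgroup $G'=\rho_x^{-1}(R_x)\cap\rho_y^{-1}(R_y)$ has bounded index in $G$. By Schreier's bound it has generators $\tau_1,\dots,\tau_e$ with $e$ bounded.

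The automorphisms $\rho_x(\sigma)$ and $\rho_y(\sigma)$ differ by conjugation by $\kappa(\sigma)$. For $\sigma\in G'$ both act trivially on $q(\Pi)$. Hence $q\circ\kappa$ is a homomorphism from $G'$ to the centre of $q(\Pi)$.

Take the least $\nu\ge1$ with $et^{p^\nu}\le t/9$. Let $\Gamma$ be the quotient of $q(\Pi)$ by the elements $\kappa(\tau_i)^{p^\nu}$, which have depth at least $p^\nu$. This proves (3).

The homomorphism $G'\to\Gamma$ induced by $\kappa$ has image of order at most $p^{e\nu}$. Let $E$ be the fixed field of its kernel. Then (1) holds. The homomorphism in (2) sends $g\,s_y(\sigma)$ to the image of $g$ in $\Gamma$, for $g\in\Pi$ and $\sigma\in G_E$. ∎

*Proof of Theorem 1.1.* Assume $x\ne y$, and take $\Gamma$ and $E$ from Proposition 4.1. By Hermite's theorem, $E$ belongs to an effectively computable finite set of fields.

Put $\Gamma^{(1)}=\Gamma$ and $\Gamma^{(j+1)}=(\Gamma^{(j)})^p[\Gamma^{(j)},\Gamma]$, and let $a_j=\dim\Gamma^{(j)}/\Gamma^{(j+1)}$. The subgroup $\Gamma^{(j)}$ is normally generated by $a_j$ elements of depth at least $j$. Since $\Gamma/\Gamma^{(j)}$ is finite, the Golod–Shafarevich theorem and Proposition 4.1(3) give $a_jt^j\ge2t/9$. Thus
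$$a_j\ge\tfrac29(n-1)^{j-1}.\tag{4.2}$$

By Proposition 4.1(2), the group $\Gamma/\Gamma^{(j+1)}$ defines a geometrically connected Galois covering $Y_j\to\mathbb P^1_E$ in which $x$ and $y$ split completely. Since $\Gamma/\Gamma^{(2)}=\Pi/\Pi_2$, the curve $X=Y_1$ is the base change to $E$ of the fixed curve $X_y$. The inertia groups have order $p$ and inject into $\Pi/\Pi_2$. Hence $Y_j\to X$ is an étale torsor under $\Gamma^{(2)}/\Gamma^{(j+1)}$. For $j\ge2$, this group has length at most $j$ and order at least $p^{a_j}$.

Choose $P,Q\in X(E)$ above $x,y$, and put $H=h(P)$. We may assume $H\geq3$. By (4.2), there is an index $j$ with $2\le j\le c+\log\log H$ and $p^{a_j}\ge H$. Proposition 2.2 gives
$$\log H\le c\,(c+\log\log H).$$
There are finitely many possibilities for $(E,X,Q)$, so $c$ is effective and independent of $x$. This bounds $H$, and therefore the height of $x$. ∎

## 5. Bounds for the cohomology

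**Lemma 5.1.**

1. *If a number field $E$ has root discriminant at most $R$, then $\log|\operatorname{Cl}(E)|\le(\frac12+o(1))[E:\mathbb Q]\log R$ as $R\to\infty$.*
2. *Let $S_F$ be the set of places of $F$ above $S$. For every $k$,*
$$h_k\le\tfrac12[F:\mathbb Q]+|S_F|+\operatorname{rk}_p\operatorname{Cl}(F).$$
3. *If $L$ is a real abelian field of degree $d$ and root discriminant at most $R$, then*
$$h_2\le1+|S|+d+\tfrac32d\log R.$$

*Proof.* By [Le, Theorem 6.5], the class number of $E$ is at most $\big(e\sqrt R\,(1+\log R)\big)^{[E:\mathbb Q]}$. This gives (1).

For (2), restriction to $F$ is injective because $p\nmid[F:L]$. By Kummer theory and the unit theorem, the right side of (2) bounds $\dim H^1(G_{F,S},\mu_p)$.

For (3), complex conjugations act trivially on $\mu_p^{\otimes2}$. Tate's Euler characteristic formula and his description of $K_2$ [Ta] therefore give
$$h_2\le1+\dim H^2(G_{L,S},\mu_p^{\otimes2})=1+\dim K_2(\mathcal O_{L,S})/p\le1+|S|+\operatorname{ord}_p|K_2(\mathcal O_L)|.$$
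By the odd part of the Birch–Tate formula [MW], the last term equals $\operatorname{ord}_p(w_2\zeta_L(-1))$. Here $w_2$ is the largest integer $w$ such that $\operatorname{Gal}(L(\mu_w)/L)$ is killed by $2$, and $w_2\zeta_L(-1)$ is a non-zero integer.

The functional equation and the bound $\zeta_L(2)\le\zeta(2)^d$ give $|\zeta_L(-1)|\le12^{-d}R^{3d/2}$. If $w_2=\prod\ell^{e_\ell}$, then $L$ contains the linearly disjoint fields $\mathbb Q(\zeta_{\ell^{e_\ell}})^+$ for odd $\ell$, and $\mathbb Q(\zeta_{2^{e_2-1}})^+$. Comparing degrees gives $w_2\le24d^3\le(12e)^d$. Thus $\log|w_2\zeta_L(-1)|\le d+\frac32d\log R$, and (3) follows since $\log p>1$. ∎

## 6. On the equation $rx^2+z^{2p}=y^r$

Let $r\equiv3\pmod4$ be a prime with $r>2m+1$, and let $p$ be an odd prime. Put $\zeta=\zeta_r$, $K=\mathbb Q(\zeta)^+$ and $d=(r-1)/2$. The congruence on $r$ ensures that $\sqrt{-r}\in\mathbb Q(\zeta)$. This will give $r$ branch points over a field of degree only $d$.

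### 6.1. The admissible point attached to a solution

Let $(a,b,c)$ be a solution of (1.3) as in Theorem 1.2. Write $Aa^2+Cc^{2p}=u^2+rv^2$, where one of $u,v$ is $a$ and the other is $mc^p$.

The number $\gamma=(u+v\sqrt{-r})/\sqrt B$ is an algebraic integer of norm $b^r$. By primitivity and the parity hypothesis, it is coprime to $\bar\gamma$. The class number of $\mathbb Q(\sqrt{-r})$ is less than $r$, and its units are $\pm1$. Hence $\gamma=\alpha^r$ for an algebraic integer $\alpha$ of this field.

For a suitable choice of $\beta=\pm\bar\alpha$, the numbers $\ell_i=\alpha-\zeta^i\beta$ satisfy
$$\prod_{i\bmod r}\ell_i=\alpha^r-\beta^r=\varepsilon c^p,\qquad\varepsilon\mid2m\sqrt{-r}.\tag{6.1}$$
Put $\xi=\alpha/\beta$. Then $\xi\bar\xi=1$, and the absolute logarithmic height of $\xi$ is $\frac12\log b$.

The $\ell_i$ are pairwise coprime away from $r$. Suppose that $i\ne0$ and that a prime above a rational prime $q\mid2m$ divides $\ell_i$. Then $\xi$ has order $r$ in $\mathbb F_{q^2}^\times$, which is impossible since $r>q+1$. It follows from (6.1) that
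$$p\mid\operatorname{ord}_{\mathfrak q}(\ell_i)\quad\text{for all }\mathfrak q\nmid r\text{ if }i\neq0,\text{ and for all }\mathfrak q\nmid2mr\text{ if }i=0.\tag{6.2}$$

The transformation $\theta(w)=\sqrt{-r}\,(w-1)/(w+1)$ sends the elements of $\mathbb Q(\zeta)$ of absolute value $1$ into $\mathbb P^1(K)$. Its determinant is a unit away from $2r$. Take
$$L=K,\qquad S=\{\text{places above }2mrp\},\qquad\mathcal B=\theta(\mu_r),\qquad n=r-1.$$
By (6.2), the point $x=\theta(\xi)$ is admissible. The pair $(\alpha,\beta)=(1,-1)$ also satisfies (6.1), and gives the admissible point $y=\theta(-1)=\infty$. The estimates below for $\delta(x)$ apply equally to $\delta(y)$.

### 6.2. The rank of the cross-ratios

Put $\pi_i=(1-\zeta^i)(1-\zeta^{-i})$ for $i\neq0$. The next argument is in the style of Eichler's work on the first case of Fermat's Last Theorem.

**Lemma 6.1.** *Let $M\geq1$ satisfy $pM(M+1)/2<r-1$. The $\pi_i$ with $1\le i\le M$ and $p\nmid i$ are linearly independent in $K^\times/K^{\times p}$.*

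*Proof.* Since $p\ne r$, the roots of unity in $\mathbb Q(\zeta)$ are $p$-th powers. A relation with exponents $e_i$ therefore makes $\eta=\prod(1-\zeta^i)^{e_i}$ a $p$-th power in $\mathbb Q(\zeta)$. If $\phi$ is the Frobenius at $p$, then $\phi(\eta)\equiv\eta^p\pmod{p^2}$.

Write $(1-T)^p=1-T^p+pf(T)$, and put $R(T)=f(T)/(1-T)^p$. Then
$$\frac{\phi(1-\zeta^i)}{(1-\zeta^i)^p}=1-pR(\zeta^i),$$
so $\sum e_iR(\zeta^i)\equiv0\pmod p$. Clearing denominators in $\sum e_iR(T^i)$ gives a polynomial over $\mathbb F_p$ of degree less than $r-1$ which is divisible by the $r$-th cyclotomic polynomial. Hence $\sum e_iR(T^i)=0$ in $\mathbb F_p(T)$.

Modulo $p$, the polynomial $f$ is non-zero of degree less than $p$. So $R$ has a pole at $1$ and no other pole. If $i$ is the largest index with $p\nmid e_i$, the pole of $R(T^i)$ at a primitive $i$-th root of unity cannot cancel. Thus $p$ divides every $e_i$. ∎

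**Proposition 6.2.** *We have $\delta(x)\le d+1+\operatorname{rk}_p\operatorname{Cl}(K)$. If $p\nmid r-1$ and $M$ is as in Lemma 6.1, then also $\delta(x)\le r+2-2M/3$.*

*Proof.* Put $\eta_i=\ell_i\bar\ell_i\in K$. Let $W\subset K^\times/K^{\times p}$ be spanned by the $\eta_i$ and the $\pi_i$. The cross-ratios defining $\delta(x)$ have the form
$$\lambda=\frac{(\zeta^i-\zeta^j)\,\ell_k}{(\zeta^i-\zeta^k)\,\ell_j}.$$
They are real, so $\lambda^2=\lambda\bar\lambda\in W$. Hence $\delta(x)\le\dim W$.

Let $V\subset K^\times/K^{\times p}$ consist of the classes all of whose valuations are divisible by $p$. There is an exact sequence
$$0\to\mathcal O_K^\times/\mathcal O_K^{\times p}\to V\to\operatorname{Cl}(K)[p]\to0.\tag{6.3}$$
The prime of $K$ above $r$ is generated by $\pi_1$. By (6.2) we have $W\subset V+\langle\pi_1,\eta_0\rangle$, which gives the first bound.

Now suppose that $p\nmid r-1$. After extending scalars to $\overline{\mathbb F}_p$, we decompose under the $d$ characters $\chi$ of $\mathcal G=\operatorname{Gal}(K/\mathbb Q)$. This group is identified with $\operatorname{Gal}(\mathbb Q(\zeta)/\mathbb Q(\sqrt{-r}))$, so it permutes the $\eta_i$ by multiplying the index by squares modulo $r$. Thus $W$ is generated as a $\mathcal G$-module by $\eta_0,\eta_1,\eta_{-1}$ and $\pi_1$, where $\eta_0\in\mathbb Q$. The trivial component of $W$ has dimension at most $4$. For $\chi\ne1$ we have $W_\chi\subset V_\chi$, because $\mathcal G$ fixes $\pi_1$ and $\eta_0$ modulo $V$.

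Let $W^0$ be the span of the $\pi_i$. It is a cyclic $\mathcal G$-module, so by Lemma 6.1 at least $2M/3$ characters occur in it. There are two cases for $\chi\ne1$.

- If $W^0_\chi=0$, then $W_\chi$ is spanned by the components of $\eta_1$ and $\eta_{-1}$. So $\dim W_\chi\le2$.
- If $W^0_\chi\ne0$, the cyclotomic units span the one-dimensional $\chi$-component of $\mathcal O_K^\times/\mathcal O_K^{\times p}$. Thaine's theorem [Wa, Theorem 15.2] says that, for $p\nmid2[K:\mathbb Q]$, every element of $\mathbb Z[\mathcal G]$ which kills the $p$-part of the units modulo cyclotomic units also kills the $p$-part of $\operatorname{Cl}(K)$. So the $\chi$-component of $\operatorname{Cl}(K)[p]$ vanishes, and (6.3) gives $\dim W_\chi\le1$.

Altogether, $\dim W\le4+2(d-1)-(2M/3-1)=r+2-2M/3$. ∎

### 6.3. Conclusion

*Proof of Theorem 1.2.* Fix $m$ and let $r\to\infty$. We must verify (1.2), which reads
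$$\delta+\Sigma<r-2,\qquad\Sigma=\sum_{k\ge2}h_k(r-2)^{1-k}.$$
The fields $K$ and $F$ have root discriminants at most $r$ and $pr$, and $[F:\mathbb Q]\le pr/2$. The residue degrees in $K$ of the primes dividing $2m$ tend to infinity, so $|S_F|\le(2+o(1))[F:\mathbb Q]$. Lemma 5.1 gives
$$h_2=O(r\log r),\qquad h_k\le\frac{pr}2\Big(\frac52+o(1)+\Big(\frac12+o(1)\Big)\frac{\log pr}{\log p}\Big).$$

Suppose first that $r^{3/5}\le p\le r^2/30$. Then $h_k\le2pr$ for large $r$, so $\Sigma\le r/15+o(r)$. By Lemma 5.1(1), $\operatorname{rk}_p\operatorname{Cl}(K)\le5r/12+o(r)$. The first bound of Proposition 6.2 lets us take $\delta=11r/12+o(r)$. Hence $\delta+\Sigma\le59r/60+o(r)$.

Suppose next that $p<r^{3/5}$. Then $h_k=O(pr\log r)$, so $\Sigma=O(\log r)$. We may take $M=\lfloor r^{1/5}\rfloor$ in Proposition 6.2, which gives $\delta+\Sigma\le r-\frac23r^{1/5}+O(\log r)$.

In both cases (1.2) holds for $r\ge r_0(m)$. Theorem 1.1 bounds the height of $\xi$, and hence $b$. Since $A,C>0$, it also bounds $a$ and $c$. ∎

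**Remark 6.3.** For $p\ge r^{3/5}$ the proof does not use the hypothesis $p\nmid r(r-1)$.

**Proposition 6.4.** *Let $m=1$, let $r\ge11$ be a prime with $r\equiv3\pmod4$, and let $p$ be an odd prime not dividing the class number of $K(\zeta_p)$. Then the conclusion of Theorem 1.2 holds.*

*Proof.* Since $p\nmid[F:K]$, the class number of $K$ is prime to $p$. So we may take $\delta=d+1$.

By Kummer theory, $h_k$ is the multiplicity of a character of $\operatorname{Gal}(F/K)$ in $\mathcal O_{F,S}^\times/\mathcal O_{F,S}^{\times p}$. By the unit theorem, it is at most $1+d+|S|\le3d+2$. The left side of (1.2) is therefore at most
$$d+1+\frac{3d+2}{2d-2},$$
which is less than $2d-1=n-1$ for $d\ge5$. ∎

## 7. On the equation $x^2+z^{2p}=y^N$

Let $N=r_1r_2$ with $r_1\le r_2$ odd primes, and let $(a,b,c)$ be a primitive solution of (1.4). We may assume $c\ne0$. Then $b$ is odd, and $c^p+ai=\alpha^N$ for some $\alpha\in\mathbb Z[i]$ coprime to $\bar\alpha$.

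Put $\beta=-\bar\alpha$, $\xi=\alpha/\beta$ and $\ell_\zeta=\alpha-\zeta\beta$ for $\zeta\in\mu_N$. The $\ell_\zeta$ have product $2c^p$ and are pairwise coprime away from $N$. So their valuations away from $2N$ are divisible by $p$.

With $\theta(w)=i(w-1)/(w+1)$, take
$$L=\mathbb Q(\zeta_{4N})^+,\qquad S=\{\text{places above }2Np\},\qquad\mathcal B=\theta(\mu_N),\qquad n=N-1.$$
Then $x=\theta(\xi)$ is admissible. So is $y=\theta(-1)$, which corresponds to $\alpha=1$.

**Lemma 7.1.** *Both $\delta(x)$ and $\delta(y)$ are at most $N-\frac12\sqrt N+7+\operatorname{rk}_p\operatorname{Cl}(L)$.*

*Proof.* The cross-ratios are monomials in the $\ell_\zeta$, the $1-\zeta$ and roots of unity. Their valuations away from $2N$ are divisible by $p$. By the analogue of (6.3) for $L$, which has degree $\varphi(N)$,
$$\delta(x)\le\varphi(N)-1+\operatorname{rk}_p\operatorname{Cl}(L)+\sum_{q\mid2N}s_q.$$
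Here $s_q$ is the dimension over $\mathbb F_p$ of the span of the valuation vectors of the cross-ratios at the primes above $q$. Since $p$ is odd, we may compute $s_q$ in $\mathbb Q(\zeta_{4N})$.

Fix $q$, and let $\zeta'$ be the prime-to-$q$ part of $\zeta$. The extension $\mathbb Q(i,\zeta)/\mathbb Q(i,\zeta')$ is totally ramified above $q$. So $\operatorname{ord}_{\mathfrak q}(\ell_\zeta)$ depends only on the prime of $\mathbb Q(i,\zeta')$ below $\mathfrak q$. It is zero unless $\xi\equiv\zeta'\pmod{\mathfrak q}$, and this congruence forces the order of $\zeta'$ to divide $e_q=\gcd(N,q^2-1)$. The valuations of $1-\zeta$ are the same at all $\mathfrak q\mid q$. Thus every valuation vector is a function of the prime of $\mathbb Q(i,\zeta_{e_q})$ below $\mathfrak q$, and $s_q\le2\varphi(e_q)$.

We have $e_2\le3$, $e_{r_1}=1$ and $e_{r_2}\in\{1,r_1\}$. If $e_{r_2}=1$, then $N-\varphi(N)\ge r_2$ gives
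$$\delta(x)-\operatorname{rk}_p\operatorname{Cl}(L)\le N-r_2+7.$$
If $e_{r_2}=r_1$, then $r_2\ge2r_1-1$ and $N-\varphi(N)=r_1+r_2-1$, so
$$\delta(x)-\operatorname{rk}_p\operatorname{Cl}(L)\le N-(r_2-r_1)+4\le N-\tfrac12r_2+5.$$
Since $r_2\ge\sqrt N$, the bound follows. The same argument applies to $y$. ∎

*Proof of Theorem 1.3.* Exclude the primes $p<\sqrt N$, and those with $\operatorname{rk}_p\operatorname{Cl}(L)>\frac14\sqrt N$. There are $o(\sqrt N)$ of the first kind. Each remaining excluded prime contributes at least $\frac18\sqrt N\log N$ to $\log|\operatorname{Cl}(L)|$. By Lemma 5.1(1) there are at most $(4+o(1))\sqrt N$ of them. So at most $5\sqrt N$ primes are excluded when $N$ is large.

Let $p\le N^{3/2}/30$ be any other prime. The field $F$ has degree at most $pN$ and root discriminant at most $4pN$, and $|S_F|\le4[F:\mathbb Q]$. Lemma 5.1 gives $h_2=O(N\log N)$, and $h_k\le7pN$ for all $k$. By Lemma 7.1, we can choose $\delta$ so that the left side of (1.2) is at most
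$$N-\Big(\frac12-\frac14-\frac7{30}+o(1)\Big)\sqrt N=N-\Big(\frac1{60}+o(1)\Big)\sqrt N.$$
For large $N$ this is less than $N-2$. Theorem 1.1 bounds the height $\frac12\log b$ of $\xi$, and therefore the solution. ∎

**Remark 7.2.** For prime $N$ we have $N-\varphi(N)=1$, and the count above leaves no margin. We do not know how to treat (1.4) in that case by this method.

## References

[Al] L. Alpöge, *Modularity and effective Mordell I*, preprint, 2021.

[BCDF] N. Billerey, I. Chen, L. Dieulefait, N. Freitas, *Legendre descent for generalized Fermat equations*, arXiv:2612.35775.

[Bom] E. Bombieri, *On Weil's "théorème de décomposition"*, Amer. J. Math. 105 (1983).

[Bos] J.-B. Bost, *Potential theory and Lefschetz theorems for arithmetic surfaces*, Ann. Sci. École Norm. Sup. 32 (1999).

[CKV] P.-J. Cazorla García, A. Koutsianas, L. Villagra Torcomian, *The generalized Fermat equation $Ax^2+By^r=Cz^p$ and applications*, arXiv:2605.02632.

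[CPV] P.-J. Cazorla García, A. Pacetti, L. Villagra Torcomian, *Trivial solutions in generalized Fermat equations*, arXiv:2611.10667.

[CVV] S. Checcoli, F. Veneziano, E. Viada, *The explicit Mordell conjecture for families of curves*, Forum Math. Sigma 7 (2019).

[Da] H. Darmon, *Rigid local systems, Hilbert modular forms, and Fermat's last theorem*, Duke Math. J. 102 (2000).

[DG] H. Darmon, A. Granville, *On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$*, Bull. London Math. Soc. 27 (1995).

[Er] M. Ershov, *Golod–Shafarevich groups: a survey*, Internat. J. Algebra Comput. 22 (2012).

[FKV] G. Frey, E. Kani, H. Völklein, *Curves with infinite $K$-rational geometric fundamental group*, in Aspects of Galois Theory, Cambridge, 1999.

[Fr] N. Freitas, *On Fermat-type equations of signature $(r,r,p)$*, arXiv:2609.32509.

[HMR] F. Hajir, C. Maire, R. Ramakrishna, *Cutting towers of number fields*, Ann. Math. Québec 45 (2021).

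[Ih] Y. Ihara, *How many primes decompose completely in an infinite unramified Galois extension of a global field?*, J. Math. Soc. Japan 35 (1983).

[Ki] M. Kim, *The motivic fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ and the theorem of Siegel*, Invent. Math. 161 (2005).

[Le] H. W. Lenstra, *Algorithms in algebraic number theory*, Bull. Amer. Math. Soc. 26 (1992).

[LMT] A. Laradji, M. Mignotte, N. Tzanakis, *On $px^2+q^{2n}=y^p$ and related Diophantine equations*, J. Number Theory 131 (2011).

[MW] B. Mazur, A. Wiles, *Class fields of abelian extensions of $\mathbb Q$*, Invent. Math. 76 (1984).

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[Ta] J. Tate, *Relations between $K_2$ and Galois cohomology*, Invent. Math. 36 (1976).

[Wa] L. Washington, *Introduction to Cyclotomic Fields*, 2nd ed., Springer, 1997.
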